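\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\no}[1]{\mathopen{:}#1\mathclose{:}}

\begin{document}

\title[A uniform proof of the CDSW conjecture]{A uniform proof of the
Cachazo-Douglas-Seiberg-Witten conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

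\begin{abstract}
A conjecture of Cachazo, Douglas, Seiberg, and Witten describes the
classical chiral ring of supersymmetric gauge theory with a simple gauge
algebra. Etingof derived it from three finer conjectures, which he
established for the classical Lie algebras and for $G_2$ [E]. The existing
proofs of the full statement proceed type by type.

We prove Etingof's three conjectures, and with them the CDSW conjecture, by
one elementary argument valid for every simple Lie algebra. It consists of a
polynomial interpolation on the alcoves of the affine Weyl group and a count
of the walls of an alcove.
\end{abstract}

\maketitle

\section{The CDSW conjecture}

Throughout, $\g$ is a complex simple Lie algebra of rank $r$, with highest
root $\theta$ and half-sum of positive roots $\rho$. The invariant form is
normalized by $(\theta,\theta)=2$, so the dual Coxeter number is
$g=(\rho,\theta)+1$. Let $t_a$ be an orthonormal basis of $\g$, and let
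$R=\wedge(\g\oplus\g)$ be the exterior algebra on generators $X_a$, $Y_a$ of
bidegrees $(1,0)$, $(0,1)$. Then $X=\sum X_at_a$ and $Y=\sum Y_at_a$ are odd
elements of the Lie superalgebra $R\otimes\g$. Denote by $A$ the quotient of
$R$ by the components of $[X,X]$, $[X,Y]$, $[Y,Y]$, and put $S=(X,Y)$.

\begin{conjecture}[{[CDSW]}]\label{cdsw}
(i) The element $S$ generates $A^\g$.

(ii) $S^g=0$ in $A$.

(iii) $S^{g-1}\ne0$ in $A$.
\end{conjecture}

The classical types were treated in [CDSW,W], and $G_2$ in [EK], where
abelian ideals were brought into the problem. Etingof [E] proposed three
stronger statements and proved them for these types. For classical $\g$ he
used Weyl's fundamental theorem of invariant theory, a dimension count of
Kostant, and Witten's calculation of $S^g$. Kumar [Ku] proved part (i) for
all $\g$ through the cohomology of the affine Grassmannian. Cederwall and
Ferretti [CF] treated the exceptional types, using computed tables of
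representations and a description of all invariants in terms of traces.

\section{Results}

Following [EK,E], let $B$ be the quotient of $\wedge\g$ by the components of
$[X,X]$, and let $E=(B\otimes B)^\g$. Put $\mu=[X,Y]$, and let $L\subset E$
consist of the invariants in the ideal generated by the components of $\mu$.
Thus $A^\g=E/L$. We write $E_d$ for the part of $E$ of bidegree $(d,d)$, and
call $d$ the degree.

Let $p_1,\dots,p_r$ be homogeneous generators of $(S\g)^\g$, of degrees
$2=d_1<d_2\le\dots\le d_r$, with $p_1(y)=(y,y)$. We regard an invariant $p$
of degree $k$ as a symmetric $k$-linear form, extended to $R\otimes\g$, and
set
$$
\widehat p=p(\mu^{k-2},X,Y)\in E_{k-1},
$$
where $\mu^{k-2}$ means $k-2$ arguments equal to $\mu$. Up to the factor
$k(k-1)$, this is the element introduced in [E]. Note that $\widehat p_1=S$,
and that $\widehat p_j\in L$ for $j>1$.

\begin{theorem}\label{main}
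For every simple Lie algebra $\g$ the following hold.

(a) The elements $\widehat p_1,\dots,\widehat p_r$ generate $E$.

(b) They satisfy no relation of degree less than $g$. They satisfy a relation
of degree $g$ in which the coefficient of $\widehat p_1^{\,g}$ is nonzero.

(c) The ideal $L$ is generated by $\widehat p_2,\dots,\widehat p_r$.
\end{theorem}

This contains Conjectures 2.3, 2.8 and 2.10 of [E], and gives at once

\begin{corollary}
$A^\g=\C[S]/(S^g)$; that is, Conjecture \ref{cdsw} holds for all $\g$.
\end{corollary}

The proof has two steps. In Section 4 we identify $E$ with the associated
graded of the algebra of functions on the set of abelian ideals, and obtain
(a) and (b) by interpolating these functions with Casimir eigenvalues. In
Section 5 we construct a linear form on $E$ that kills $L$ but not
$S^{g-1}$, which gives (c). We need no classification, no fundamental theorem
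of invariant theory, no cohomology and no machine computation. Apart from
textbook material, we use only the four classical facts (F1)--(F4) below.

\section{Abelian ideals and alcoves}

Fix a Cartan subalgebra $\h=\h^*$ and a Borel subalgebra, with simple roots
$\alpha_1,\dots,\alpha_r$ and Weyl group $W$. Choose the $t_a$ in
$\sqrt{-1}$ times a compact real form adapted to $\h$, and let
$\langle\,,\rangle$ be the Hermitian product on $\g$ and $\wedge\g$ for which
they are orthonormal. Take root vectors $e_\alpha$ of length $1$, with
$e_{-\alpha}$ adjoint to $e_\alpha$. The Casimir $C=\sum t_a^2$ acts on $\g$
by $2g$.

The letters $\fa,\fb,\fc$ denote abelian ideals of the Borel subalgebra,
viewed as sets of roots. We write $\fb\prec\fa$ if $\fb\subset\fa$ and
$|\fa|=|\fb|+1$. The vector $v_\fa=\bigwedge_{\alpha\in\fa}e_\alpha$ is a
highest weight vector of weight $\lambda_\fa=\sum_{\alpha\in\fa}\alpha$. It
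generates an irreducible module $V_\fa\subset\wedge\g$.

The hyperplanes $(x,\alpha)=ng$, for $\alpha$ a root and $n\in\mathbb Z$, cut
$\h_{\mathbb R}$ into alcoves. The fundamental alcove $\cA$ is given by
$h_0,\dots,h_r>0$, where
$$
h_0(x)=g-(x,\theta),\qquad h_i(x)=(x,\alpha_i^\vee)\quad(i\ge1).
$$
The affine Weyl group is generated by the reflections
$s_ix=x-h_i(x)\alpha_i$, where $\alpha_0=-\theta$. We mark the alcove $w\cA$
with the point $x=w\rho$, and call $\ell(x)=\ell(w)$ the length of $x$. It is
the number of hyperplanes separating $x$ from $\rho$. The dominant point of a
$W$-orbit of marked points is its unique shortest element.

The affine coroots $h(x)=(x,\alpha^\vee)-2ng/(\alpha,\alpha)$ are permuted by
the affine Weyl group. Each is an integer combination of the $h_i$ with
coefficients of one sign, and $h_i(\rho)=1$ for all $i$. Hence
\begin{equation}\label{wall}
\{h=0\}\text{ is a wall of the alcove marked with }x\iff h(x)=\pm1.
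\end{equation}

\medskip
{\bf (F1)} (Kostant [K1,K2]) The modules $V_\fa$ are pairwise
non-isomorphic. The sum $H_d=\bigoplus_{|\fa|=d}V_\fa$ is the eigenspace of
$C$ in $\wedge^d\g$ with eigenvalue $2gd$, and $H=\bigoplus H_d$ is the
orthogonal complement of the kernel of $\wedge\g\to B$.

{\bf (F2)} (Peterson; see [K3,S]) The map
$\fa\mapsto x_\fa=\rho+\lambda_\fa$ is a bijection from abelian ideals to
marked points in $2\cA$. The hyperplanes separating $x_\fa$ from $\rho$ are
$(x,\alpha)=g$, $\alpha\in\fa$. In particular $\ell(x_\fa)=|\fa|$.

{\bf (F3)} (Bott [B]) The generating function of dominant marked points by
length is $\prod_j(1-t^{d_j-1})^{-1}$.

{\bf (F4)} ([PRV]) Let $V_\lambda$ be irreducible with highest weight vector
$v_\lambda$. A highest weight vector of weight $\lambda+\beta$ in
$V_\lambda\otimes\g$ is determined by its component $v_\lambda\otimes y$.
Here $y$ has weight $\beta$, and
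$(\ad e_{\alpha_j})^{(\lambda,\alpha_j^\vee)+1}y=0$ for all $j$. So for
$\beta\ne0$ the module $V_{\lambda+\beta}$ occurs at most once, and only if
$\beta$ is a root. The multiplicity of $V_\lambda$ is at most the number of
$j$ with $(\lambda,\alpha_j)\ne0$.
\medskip

The next statement is known [K4,CP,S]; here is a short proof.

\begin{proposition}\label{length}
The least length of a dominant marked point outside $2\cA$ is $g$.
\end{proposition}

\begin{proof}
A minimal gallery from $\cA$ to such a point stays in the dominant chamber.
So it leaves $2\cA$ through the hyperplane $(x,\theta)=2g$, from the alcove
of some $\fb$. By (\ref{wall}), this hyperplane is a wall of the alcove of
$\fb$ if and only if $(\lambda_\fb,\theta)=g$. Every nonzero ideal contains
$\theta$, and $(\alpha,\theta)\in\{0,1\}$ for the other positive roots. So
the condition says that exactly $g-1$ roots of $\fb$ are not orthogonal to
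$\theta$. This gives the lower bound. Since $\theta$ is dominant, these $g-1$
roots form an abelian ideal themselves. It satisfies the same condition, and
crossing the wall from its alcove gives a point of length $g$.
\end{proof}

We now let $R$ act on $\wedge\g$. Let $\epsilon_a$ be left multiplication by
$t_a$, and let $\iota_a$ be its adjoint. For $F\in R$, the operator $\no{F}$
is obtained by writing the $X_a$ to the left of the $Y_a$ and substituting
$\epsilon_a$ for $X_a$ and $\iota_a$ for $Y_a$. By (F1), the space $H$ is
preserved by the $\iota_a$ and killed by the components of $\no{[Y,Y]}$. The
orthogonal projection $\pi$ onto $H$ kills the ideal of $[X,X]$. Therefore
$F\mapsto\pi\,\no{F}|_{H_j}$ gives isomorphisms of $\g$-modules
\begin{equation}\label{hom}
B_i\otimes B_j\cong\Hom(H_j,H_i).
\end{equation}
In particular $E=\bigoplus E_d$.

If $F\in R^\g$ has bidegree $(d,d)$, then $\no{F}$ preserves degrees and
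commutes with $\g$. By (F1) it acts on each $V_\fa$ by a scalar $F(\fa)$,
which depends only on the image of $F$ in $E_d$. This scalar is zero for
$|\fa|<d$. By (\ref{hom}), its values for $|\fa|=d$ are arbitrary and
determine $F\in E_d$. Let $z_\fa$, $|\fa|=d$, be the corresponding basis of
delta functions in $E_d$.

By triangularity, every function on the set of abelian ideals is uniquely of
the form $\fa\mapsto\sum_jF_j(\fa)$ with $F_j\in E_j$. We say that it has
\emph{order} $\le d$, with \emph{symbol} $F_d$, if $F_j=0$ for $j>d$. For
$F,F'$ as above, $\no{F}\,\no{F'}$ equals $\no{FF'}$ plus normal ordered
invariants of lower degree. So in a product of functions, orders add and
symbols multiply.

\section{Generators and relations}

Let $p$ be an invariant of degree $k=n+2$. Modulo the components of $[Y,Y]$
we have $(\ad Y)^2=0$, hence $[Y,\mu]=0$. Invariance of $p$ under $\ad Y$,
applied to the arguments $(\mu^{k-1},X)$, gives $p(\mu^k)=0$. Applied to
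$(\mu^{n-1},Z,X,Y')$, where $n\ge1$, $Z$ and $Y'$ are odd, and $[Y,Y']=0$, it
gives
\begin{equation}\label{key}
p(\mu^n,Z,Y')=p(\mu^{n-1},[Y,Z],X,Y').
\end{equation}

By Harish-Chandra's theorem, the symmetrization of $p_j$ in $U(\g)$ acts on
$V_\lambda$ by $c_j(\lambda+\rho)$, where $c_j$ is a $W$-invariant polynomial
with leading term $p_j|_\h$.

\begin{proposition}\label{symbol}
The function $\fa\mapsto c_j(x_\fa)$ has order $\le d_j-1$, with symbol
$(-1)^{d_j}d_jg\,\widehat p_j$.
\end{proposition}

\begin{proof}
Put $p=p_j$ and $k=d_j=n+2$. An element $y\in\g$ acts on $\wedge\g$ as
$\no{(X,[y,Y])}=-\no{(y,\mu)}$. So $y^k$ acts as the normal ordering of
$$
(-1)^k\Bigl((y,\mu)^k+\binom k2(y,\mu)^{n}\,(X,[y,[y,Y]])\Bigr)
$$
plus terms of degree $\le k-2$. Moreover
$(X,[y,[y,Y]])=-\sum_a(y,[t_a,X])(y,[t_a,Y])$. The powers $y^k$ span $S^k\g$,
so the symmetrization of $p$ acts as the normal ordering of
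$$
(-1)^k\Bigl(p(\mu^k)-\binom k2\psi\Bigr),\qquad
\psi=\sum_ap(\mu^n,[t_a,X],[t_a,Y]),
$$
plus terms of degree $\le k-2$. Since $p(\mu^k)=0$ in $E$, it remains to show
that $(n+1)\psi=-2g\,\widehat p$ in $E$.

Apply invariance under $t_a$ to $(\mu^n,X,[t_a,Y])$ and sum over $a$:
$$
n\sum_ap(\mu^{n-1},[t_a,\mu],X,[t_a,Y])+\psi+2g\,\widehat p=0.
$$
Substitute $[t_a,\mu]=[Y,[t_a,X]]+[X,[t_a,Y]]$. The second summand
contributes nothing, because the tensor $\sum_a[t_a,Y]\otimes[t_a,Y]$ is, up
to sign, the matrix of $(\ad Y)^2=0$. The first contributes $n\psi$, by
(\ref{key}) with $Z=[t_a,X]$ and $Y'=[t_a,Y]$.
\end{proof}

Give $c_j$ the weight $d_j-1$, and give linear functions on $\h$ the weight
$1$. Let $\cF_d\subset\C[\h]$ be the span of the monomials of weight $\le d$
in these elements. Let $\cP_d\subset\cF_d$ be the span of those involving
only the $c_j$.

Consider the divided differences $\partial_if=(f\circ s_i-f)/h_i$,
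$0\le i\le r$. They satisfy
\begin{equation}\label{leib}
\partial_i(ff')=(\partial_if)f'+f\,\partial_if'+h_i\,\partial_if\,\partial_if'.
\end{equation}
For linear $f$ we have $\partial_if=-f(\alpha_i)$. For $i\ge1$ we have
$\partial_ic_j=0$. Finally $c_j(s_0x)=c_j(x-g\theta)$ by $W$-invariance, so
$\partial_0c_j$ is a polynomial of ordinary degree $\le d_j-2$. Together with
(\ref{leib}), this gives $\partial_i\cF_d\subset\cF_{d-1}$, where
$\cF_{-1}=0$.

Expanding the definition, we see that
\begin{equation}\label{tri}
(\partial_{i_m}\cdots\partial_{i_1}f)(\rho)
=\gamma f(s_{i_1}\cdots s_{i_m}\rho)+\cdots,
\end{equation}
where the dots stand for a combination of values of $f$ at marked points of
length $<m$, and $\gamma^{-1}=\prod_kh_{i_k}(s_{i_{k+1}}\cdots s_{i_m}\rho)$.
If the word $s_{i_1}\cdots s_{i_m}$ is reduced, all these factors are
positive.

\begin{proposition}\label{interp}
Let $x$ be a dominant marked point of length $d$. There is a unique
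$f_x\in\cP_d$ which equals $1$ at $x$ and vanishes at the other dominant
marked points of length $\le d$. The coefficient of $c_1^d$ in $f_x$ is
nonzero.
\end{proposition}

\begin{proof}
Suppose that $f\in\cP_d$ vanishes at the dominant marked points of length
$\le d$. Being $W$-invariant, it vanishes at all marked points of length
$\le d$. The left side of (\ref{tri}) is zero for $m>d$, so by induction on
length $f$ vanishes at every marked point. These are Zariski dense, so $f=0$.
Thus $\cP_d$ embeds in the space of functions on dominant marked points of
length $\le d$. By (F3) the two spaces have the same dimension, which proves
the first claim.

Let $D=\sum_{i=0}^rm_i\partial_i$, where the $m_i$ are the positive integers
with $m_0=1$ and $\sum m_i\alpha_i=0$. Among the marked points of length
$\le d$, the polynomial $f_x$ is nonzero only at $x$. So in the expansion of
$D^df_x$ by (\ref{tri}), the reduced words for $x$ contribute positive
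numbers and all other words contribute zero. Hence $D^df_x\ne0$.

Let $\cJ_d\subset\cF_d$ be the span of the monomials of weight $\le d$ other
than $c_1^d$. Then $\cJ_0=0$ and $\cF_{d-1}\subset\cJ_d$. It suffices to show
that $D\cJ_d\subset\cJ_{d-1}$, for then $f_x\notin\cJ_d$. This is clear on
monomials of weight $<d$. Any other monomial in question has the form $ff'$,
where $f$ is linear or $f=c_j$ with $j>1$. By (\ref{leib}),
$$
D(ff')=(Df)f'+f\,Df'+\sum m_ih_i\,\partial_if\,\partial_if'.
$$
The last two terms lie in $\cJ_{d-1}$, thanks to the factors $f$ and $h_i$.
If $f$ is linear, then $Df=0$. If $f=c_j$ with $j>1$, then $Df$ has ordinary
degree $\le d_j-2$, and $d_j-2\ge1$. So $Df\in\cJ_{d_j-2}$ and
$(Df)f'\in\cJ_{d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (a), (b)]
Let $\ell(x)=d$. By Proposition \ref{symbol}, the function
$\fa\mapsto f_x(x_\fa)$ has order $\le d$. Its symbol $F_x$ is obtained from
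the weight $d$ part of $f_x$ by replacing each $c_j$ with a nonzero multiple
of $\widehat p_j$. The function vanishes for $|\fa|<d$, so it has no
components in $E_0,\dots,E_{d-1}$, and $F_x(\fa)=f_x(x_\fa)$.

If $x=x_\fa$, this says that $F_x=z_\fa$, which proves (a). If
$x\notin2\cA$, it says that $F_x=0$. By Proposition \ref{length} there is
such an $x$ of length $g$, and by Proposition \ref{interp} the relation
$F_x=0$ involves $\widehat p_1^{\,g}$. For $d<g$, Proposition \ref{length},
(F2) and (F3) show that $\dim E_d$ is the number of monomials of degree $d$
in the $\widehat p_j$. So there is no relation of degree $d$.
\end{proof}

\section{The ideal $L$}

In this section $1\le d<g$, $|\fa|=d$, $|\fb|=d-1$ and $|\fc|=d-2$. By a
\emph{covariant} we mean an element $G\in(\g\otimes B_{d-1}\otimes B_{d-1})^\g$.
By complete reducibility, $L\cap E_d$ consists of the elements $(\mu,G)$. By
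(\ref{hom}), a covariant is the same as a $\g$-map $\g\to\End H_{d-1}$,
$y\mapsto G(y)=(y,G)$.

The operators $G(y)$ preserve each $V_\fb$. Indeed, suppose that $V_{\fb'}$
occurs in $V_\fb\otimes\g$, with $\fb'\ne\fb$ of the same size. By (F4),
$x_{\fb'}-x_\fb$ is a root. The Casimir eigenvalues agree, so $x_{\fb'}$ and
$x_\fb$ have the same norm, and they are reflections of each other in that
root. This is impossible for distinct dominant weights.

Define $\g$-maps $\Delta:H_d\to H_{d-1}\otimes\g$ and
$\widetilde G\in\End(H_{d-1}\otimes\g)$ by
$$
\Delta v=\sum_a\iota_av\otimes t_a,\qquad
\widetilde G(v\otimes y)=\sum_aG([t_a,y])v\otimes t_a.
$$
Under (\ref{hom}), the element $(\mu,G)$ becomes $\Delta^*\widetilde G\Delta$.
For $z\in E_{d-1}$, the element $Sz$ becomes $\Delta^*(z\otimes1)\Delta$.

The component of $\Delta v_\fa$ in $v_\fb\otimes\g$ is nonzero exactly when
$\fb\prec\fa$. By (F4), the same is true of its projection to
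$V_\fb\otimes\g$. For $\fb\prec\fa$, let $u_{\fa\fb}>0$ be the squared norm
of this projection. Let $\kappa_{\fa\fb}(G)$ be the scalar by which
$\widetilde G$ acts on the unique copy of $V_\fa$ in $V_\fb\otimes\g$; it
depends only on the restriction of $G$ to $V_\fb$. Then
\begin{equation}\label{up}
(Sz)(\fa)=\sum_{\fb\prec\fa}u_{\fa\fb}\,z(\fb),\qquad
(\mu,G)(\fa)=\sum_{\fb\prec\fa}u_{\fa\fb}\,\kappa_{\fa\fb}(G).
\end{equation}

\begin{proposition}\label{local}
For each $\fb$ there are numbers $q_{\fb\fa}$, $\fa\succ\fb$, not all zero,
such that $\sum_\fa q_{\fb\fa}\kappa_{\fa\fb}(G)=0$ for every covariant $G$.
\end{proposition}

\begin{proof}
Let $n_+$ be the number of $\fa\succ\fb$, and $n_-$ the number of
$\fc\prec\fb$. Put $M=\Hom_\g(\g,\End V_\fb)$. We must show that the map
$\kappa=(\kappa_{\fa\fb})_\fa:M\to\C^{n_+}$ has rank less than $n_+$.

The alcove of $\fb$ has $r+1$ walls, and its neighbors have length at most
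$d<g$. By Proposition \ref{length} and (F2), at most $n_++n_-$ of the
neighbors are dominant. Each remaining wall is a hyperplane
$(x,\alpha_j)=0$, and then $(\lambda_\fb,\alpha_j)=0$ by (\ref{wall}). So
(F4) gives
$$
\dim M\le n_++n_--1.
$$
It now suffices to show that $\dim\ker\kappa\ge n_-$.

For $z\in E_{d-2}$, consider the covariant $G=z\mu$. We have
$\sum_bG([t_a,t_b])Y_b=z\,(t_a,[Y,\mu])=0$. Thus $\widetilde G\Delta=0$, and
all $\kappa_{\fa\fb}(G)$ vanish. We claim that if $G$ is zero on $V_\fb$,
then $z(\fc)=0$ for all $\fc\prec\fb$. This will give the required $n_-$
independent elements of $\ker\kappa$.

For $\beta\in\fb$, let $w_\beta\in H_{d-2}$ be the unit vector obtained by
contracting $e_\beta$ out of $v_\fb$, and put
$m_\beta=\langle zw_\beta,w_\beta\rangle$. If $\fc=\fb\setminus\{\beta\}$ is
an ideal, then $m_\beta=z(\fc)$. For $\xi\in\h$ we have
$(\xi,\mu)=-(X,[\xi,Y])$, so
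$$
\langle G(\xi)v_\fb,v_\fb\rangle=-\sum_{\beta\in\fb}m_\beta\,(\beta,\xi).
$$
So we need to show that $\sum m_\beta\beta=0$ forces all $m_\beta$ to vanish.

Distinct $\beta,\beta'\in\fb$ satisfy $[e_\beta,e_{\beta'}]=0$, whence
$\|[e_\beta,e_{-\beta'}]\|^2=(\beta,\beta')$. So $(\beta,\beta')\ge0$, and it
is zero unless $\beta-\beta'$ is a root. For a root $\eta>0$, the vector
$e_\eta w_\beta$ is zero unless $\beta'=\beta-\eta\in\fb$. In that case it is
a multiple of $w_{\beta'}$ of squared norm $(\beta,\beta')$. Now $C$ is a
scalar on $H_{d-2}$, and it equals $2\sum_{\eta>0}e_{-\eta}e_\eta$ plus an
element of $U(\h)$. Since $z$ commutes with $\g$, computing
$\langle zCw_\beta,w_\beta\rangle$ in two ways gives
$$
k_\beta m_\beta=\sum_{\beta'\in\fb,\ \beta'<\beta}(\beta,\beta')\,m_{\beta'},
$$
with $k_\beta$ independent of $z$. Taking $z$ to be the identity of
$H_{d-2}$, we find $k_\beta\ge0$. Consequently
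$$
\Bigl\|\sum m_\beta\beta\Bigr\|^2
=\sum\bigl((\beta,\beta)+2k_\beta\bigr)|m_\beta|^2,
$$
and the claim follows.
\end{proof}

By parts (a) and (b) of Theorem \ref{main}, $E$ agrees in degrees $<g$ with
the polynomial ring in $S,\widehat p_2,\dots,\widehat p_r$. So
$\delta=\partial/\partial S:E_d\to E_{d-1}$ is well defined.

\begin{proposition}\label{down}
The numbers $q_{\fb\fa}$ can be normalized by $\sum_\fa q_{\fb\fa}=1$, and
then
$$
(\delta F)(\fb)=\sum_{\fa\succ\fb}q_{\fb\fa}F(\fa),\qquad F\in E_d.
$$
\end{proposition}

\begin{proof}
Write $F$ as a polynomial in the $\widehat p_j$, and thereby lift it to $R$.
Replace $X$ by $X+Z$, where $Z=\sum Z_at_a$ has new odd coefficients, and
take the term linear in $Z$ modulo $[Y,Y]$. For $S$ this term is $(Z,Y)$. For
$\widehat p=p(\mu^n,X,Y)$ with $n\ge1$, by (\ref{key}) it is
$$
n\,p(\mu^{n-1},[Z,Y],X,Y)+p(\mu^n,Z,Y)=(n+1)\,p(\mu^{n-1},[Z,Y],X,Y).
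$$
So for $F$ it is $([Z,Y],G)+(Z,Y)\,\delta F$, with some covariant $G$. On
$\wedge^d\g$ we have $\no{\partial F/\partial X_a}=\iota_a\no{F}$. Taking the
coefficients of the $Z_a$, we obtain
$$
\Delta F=(\widetilde G+\delta F\otimes1)\Delta\quad\text{on }H_d.
$$
Hence $F(\fa)=\kappa_{\fa\fb}(G)+(\delta F)(\fb)$ whenever $\fb\prec\fa$, and
Proposition \ref{local} gives
$$
\sum_\fa q_{\fb\fa}F(\fa)=\Bigl(\sum_\fa q_{\fb\fa}\Bigr)(\delta F)(\fb).
$$
The values $F(\fa)$ are arbitrary, so the sum in parentheses is nonzero.
\end{proof}

\begin{proposition}\label{nonzero}
$S^{g-1}\notin L$.
\end{proposition}

\begin{proof}
We construct numbers $\tau_\fa$, $|\fa|<g$, such that
$\tau_\emptyset=1$ and
\begin{equation}\label{balance}
\tau_\fa u_{\fa\fb}=\tau_\fb q_{\fb\fa}\quad\text{for all }\fb\prec\fa.
\end{equation}
Every nonzero $\fa$ has some $\fb\prec\fa$, so (\ref{balance}) defines
$\tau_\fa$ inductively, provided two choices $\fb\ne\fb'$ agree. The only
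ideal covering both is $\fa$, and the only ideal covered by both is
$\fc=\fb\cap\fb'$. By (\ref{up}) and Proposition \ref{down}, the
$(\fb,\fb')$ entry of the identity $\delta S-S\delta=1$ on $E_{d-1}$ reads
$q_{\fb\fa}u_{\fa\fb'}=u_{\fb\fc}q_{\fc\fb'}$. Therefore
$$
\tau_\fb q_{\fb\fa}u_{\fa\fb'}=\tau_\fb u_{\fb\fc}q_{\fc\fb'}
=\tau_\fc q_{\fc\fb}q_{\fc\fb'}.
$$
This is symmetric in $\fb$ and $\fb'$, so the two choices agree.

For $F\in E_d$ put $\tau(F)=\sum_{|\fa|=d}\tau_\fa F(\fa)$. By (\ref{up}) and
(\ref{balance}),
$$
\tau\bigl((\mu,G)\bigr)=\sum_\fb\tau_\fb\sum_\fa q_{\fb\fa}\kappa_{\fa\fb}(G)=0,
\qquad
\tau(Sz)=\sum_\fb\tau_\fb z(\fb)\sum_\fa q_{\fb\fa}=\tau(z).
$$
Thus $\tau$ kills $L\cap E_{g-1}$, while $\tau(S^{g-1})=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (c)]
Let $J\subset L$ be the ideal generated by $\widehat p_2,\dots,\widehat p_r$.
Parts (a) and (b) give surjections $\C[S]/(S^g)\to E/J\to E/L$. Every nonzero
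ideal of $\C[S]/(S^g)$ contains $S^{g-1}$, so by Proposition \ref{nonzero}
the composite is injective. Hence $J=L$.
\end{proof}

{\bf Remark.} Part (a) is closely related to Kumar's identification of $E$
with the cohomology of a union of Schubert varieties in the affine
Grassmannian [Ku]. The polynomials $f_x$ play the part of Schubert classes,
and the triangularity (\ref{tri}) is familiar from the nil Hecke ring [KK].
The passage from Casimir eigenvalues to symbols is modeled on shifted
symmetric functions [OO]. The vanishing of $p(\mu^k)$ appears in [E].

{\bf Remark.} The operator $D$, and the reading of $\delta S-S\delta=1$ as a
relation between up and down operators on alcoves, come from the dual graded
graphs of Lam and Shimozono [LS]. In type $A$, the recursion for $m_\beta$ in
Proposition \ref{local} is that of the hook walk [GNW].

\bigskip
\centerline{\bf References}
\vskip .05in

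[B] R. Bott, An application of the Morse theory to the topology of
Lie-groups, Bull. Soc. Math. France 84 (1956), 251--281.

[CDSW] F. Cachazo, M. R. Douglas, N. Seiberg, E. Witten, Chiral rings and
anomalies in supersymmetric gauge theory, JHEP 12 (2002), 071.

[CF] M. Cederwall, G. Ferretti, The chiral ring of $D=4$, $\mathcal N=1$ SYM
with exceptional gauge groups, Fortschr. Phys. 72 (2024), arXiv:2311.12119.

[CP] P. Cellini, P. Papi, ad-nilpotent ideals of a Borel subalgebra III,
math/0303065.

[E] P. Etingof, On the Cachazo-Douglas-Seiberg-Witten conjecture for simple
Lie algebras, II, math/0312452.

[EK] P. Etingof, V. Kac, On the Cachazo-Douglas-Seiberg-Witten conjecture for
simple Lie algebras, math/0305175.

[GNW] C. Greene, A. Nijenhuis, H. Wilf, A probabilistic proof of a formula
for the number of Young tableaux of a given shape, Adv. Math. 31 (1979),
104--109.

[K1] B. Kostant, Eigenvalues of a Laplacian and commutative Lie subalgebras,
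Topology 3 (1965), suppl. 2, 147--159.

[K2] B. Kostant, On $\wedge\g$ for a semisimple Lie algebra $\g$, as an
equivariant module over the symmetric algebra $S(\g)$, Adv. Stud. Pure Math.
26 (2000), 129--144.

[K3] B. Kostant, The set of abelian ideals of a Borel subalgebra, Cartan
decompositions, and discrete series representations, Int. Math. Res. Notices
(1998), 225--252.

[K4] B. Kostant, Powers of the Euler product and commutative subalgebras of a
complex simple Lie algebra, Invent. Math. 158 (2004), 181--226.

[KK] B. Kostant, S. Kumar, The nil Hecke ring and cohomology of $G/P$ for a
Kac-Moody group $G$, Adv. Math. 62 (1986), 187--237.

[Ku] S. Kumar, On the Cachazo-Douglas-Seiberg-Witten conjecture for simple
Lie algebras, J. Amer. Math. Soc. 21 (2008), 797--808.

[LS] T. Lam, M. Shimozono, Dual graded graphs for Kac-Moody algebras,
math/0702090.

[OO] A. Okounkov, G. Olshanski, Shifted Schur functions, St. Petersburg Math.
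J. 9 (1998), 239--300.

[PRV] K. R. Parthasarathy, R. Ranga Rao, V. S. Varadarajan, Representations
of complex semi-simple Lie groups and Lie algebras, Ann. of Math. 85 (1967),
383--429.

[S] R. Suter, Abelian ideals in a Borel subalgebra of a complex simple Lie
algebra, Invent. Math. 156 (2004), 175--221.

[W] E. Witten, Chiral ring of $Sp(N)$ and $SO(N)$ supersymmetric gauge theory
in four dimensions, hep-th/0302194.

\end{document}
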